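# Optimal Inverse Covariance Estimation When the Sample Size Is Proportional to the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well an inverse covariance matrix can be estimated, by any method, when the ratio of sample size to dimension converges to a constant and the graph is random with independent edge weights. We give exact limits for the smallest possible Frobenius error, the best tradeoff between true and false edges, the smallest prediction loss and portfolio variance, and the mutual information. The optimal risks are all attained by one polynomial-time estimator, AltShrink, which alternates between an explicit shrinkage of eigenvalues and a shrinkage of entries. The results require a scalar equation to have a unique solution. We prove that it does, at every ratio of sample size to dimension, in three cases: the edge density is below an absolute constant, the limiting condition number is at most 4, or the weights are log-concave. In these cases there is no gap between what is statistically possible and what is computationally feasible.

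## 1 Introduction

We consider the problem of estimating a $p\times p$ inverse covariance matrix from $n$ samples, when $n$ is comparable to $p$ and may be smaller. Many estimators are available. They include the graphical lasso (Friedman et al., 2008), the pseudolikelihood-based estimators SPACE (Peng et al., 2009), CONCORD (Khare et al., 2015) and PseudoNet (Ali et al., 2016), and estimators that shrink the sample eigenvalues (Ledoit and Péché, 2011).

Ali et al. (2016) argue that such estimators should be judged by their estimation error and downstream performance, as well as by support recovery. They compare estimators on random graphs with $n$ between $0.2p$ and $0.8p$, and on a minimum variance portfolio problem. In their simulations neither method recovers the graph, and the errors differ by constant factors. Consistency theorems and minimax rates cannot resolve such differences. They leave open the question behind the comparison: what is the best performance that any estimator can reach at these sample sizes, and can it be reached efficiently?

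We answer this question for random graphs in which a constant fraction of the pairs are edges, each of a strength comparable to the sampling noise. There are then of order $p^2$ unknowns and of order $p^2$ observed numbers. The difficulty is that the prior information concerns the entries of the matrix, while the log determinant in the likelihood concerns its eigenvalues. Neither part is negligible, and the posterior is in general neither rotation invariant nor log-concave.

### 1.1 Overview of contributions

- *Estimation error and support recovery.* For each edge weight $w$, the whole data set is asymptotically equivalent to one observation of $w$ in Gaussian noise. The signal-to-noise ratio $s_*$ of this observation solves a scalar equation. This gives the smallest possible Frobenius error and the optimal ROC curve.
- *Downstream performance.* We find the smallest possible prediction loss and out-of-sample portfolio variance, and the mutual information between the matrix and the data.
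- *An optimal estimator.* AltShrink attains the optimal risks. Each iteration costs one eigendecomposition, and the number of iterations needed for a given limiting accuracy does not depend on $p$.
- *Uniqueness.* Optimality holds whenever the scalar equation, and a one-parameter perturbation of it, have unique solutions. We prove this in the three cases listed in the abstract. The first covers all sufficiently sparse graphs, with no bound on the condition number.

### 1.2 Outline

The next subsection discusses related work. Section 2 defines the model and the estimator, and Section 3 works through examples. Section 4 states the main results, and Section 5 discusses their limits. The proofs are in the supplement.

### 1.3 Related work

Earlier lower bounds for Gaussian graphical models determine orders of magnitude. They cover graph recovery (Wang et al., 2010; Misra et al., 2020), matrix norms (Cai et al., 2016) and single entries (Ren et al., 2015). They do not give the limiting risk when it is of constant order. For $n$ proportional to $p$, optimal estimators are known within the class that keeps the sample eigenvectors (Ledoit and Péché, 2011; Bun et al., 2016). That class cannot use sparsity. We are not aware of an earlier exact Bayes risk for a sparse Gaussian graphical model in this regime.

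Exact Bayes risks are known for regression with independent Gaussian designs (Reeves and Pfister, 2019; Barbier et al., 2019), and for rotation invariant designs under a high-temperature condition (Li et al., 2024). In regression, sparse priors can produce a range of sample sizes in which the best known efficient algorithms are suboptimal. For matrices of extensive rank, priors that are not rotation invariant are a recognized obstacle (Barbier and Macris, 2022; Maillard et al., 2022).

Our proofs use several earlier ideas. The alternating form of the estimator is that of expectation consistent inference and vector approximate message passing (Opper and Winther, 2005; Ma and Ping, 2017; Rangan et al., 2019). The existing analyses of those methods need a random rotation of the whole parameter space, which is absent here. We use graph matrices (Ahn et al., 2016) in the way that Jones and Pesenti (2024) use diagrams for vector iterations. Free independence of graph matrices is also central to the recent work of Potechin and Xu (2026) on the Lovász theta function and of de la Cerda et al. (2026) on ellipsoid fitting. Proving an algorithm optimal by integrating its error and comparing with the mutual information is an argument of Montanari and Tse (2006) and Deshpande et al. (2017). Our eigenvalue shrinkage comes from a loop equation, a standard device for matrix integrals; compare Matytsin (1994).

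## 2 The AltShrink estimator

Let $w$ be a symmetric random variable with variance $v\in(0,1/4)$ and a finite fourth moment. Let $w_{ij}=w_{ji}$, $i<j$, be independent copies of $w$, and put
$$\Omega^0=I+W_p,\qquad (W_p)_{ij}=w_{ij}/\sqrt p\quad(i\ne j),\qquad (W_p)_{ii}=0 .$$
The graph is Erdős–Rényi with edge density $\Pr(w\ne0)$. By Bai and Yin (1988), $\|W_p\|_{\rm op}\to2\sqrt v$. Thus $v<1/4$ is the condition that keeps the spectrum of $\Omega^0$ away from zero, and the condition number tends to $(1+2\sqrt v)/(1-2\sqrt v)$.

Let $\Sigma^0=(\Omega^0)^{-1}$, except on the vanishingly rare event $\|W_p\|_{\rm op}>\sqrt v+1/2$, where we set $\Sigma^0=I$. The rows of $X\in\mathbf R^{n\times p}$ are independent draws from $N(0,\Sigma^0)$, and $n/p\to\gamma\in(0,\infty)$. The estimator is built from two maps.

*Shrinking entries.* Let $r=sw+\sqrt s\,z$, where $z\sim N(0,1)$ is independent of $w$. Write $\eta_s(r)=\mathbf E[w\mid r]$ and $\operatorname{mmse}(s)=\mathbf E(w-\eta_s(r))^2$, and let $I_w(s)$ be the mutual information between $w$ and $r$. Define
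$$a(s)=\frac1{\operatorname{mmse}(s)}-s-\frac1v . \tag{1}$$
We have $I_w'=\operatorname{mmse}/2$ and $\operatorname{mmse}'=-\mathbf E\operatorname{Var}(w\mid r)^2$ (Guo et al., 2005, 2011). Hence $a$ is nondecreasing, with $a(0)=0$.

*Shrinking eigenvalues.* For $a\ge0$, put $b=a+1/v$ and
$$G(y)=\frac{1+y-\sqrt{(1+y)^2-4v}}{2v}.$$
For real $\lambda$, let $y(\lambda)$ be the unique positive root of
$$\frac\gamma y+G(y)-b(1+y)=\lambda . \tag{2}$$
The left side decreases from $+\infty$ to $-\infty$, so the root exists. Define
$$f(\lambda)=\frac\lambda b+y(\lambda),\qquad g(\lambda)=\frac b\gamma\,y(\lambda). \tag{3}$$
These functions depend on $(\gamma,a)$, and we apply them to symmetric matrices through the eigenvalues.

To see what they estimate, we pass to the large-matrix limit. In a tracial probability space with trace $\tau$, take three free elements: a semicircular $W$ of variance $v$, a standard semicircular $F$, and a free Poisson element $T$ of rate $\gamma$ (Mingo and Speicher, 2017). Put
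$$\Sigma=(1+W)^{-1},\qquad N=\Sigma^{1/2}T\Sigma^{1/2},\qquad Q=aW+\sqrt a\,F,\qquad B=Q-N .$$
Here $N$ is the limit of $X^TX/p$, and $Q$ is an additional noisy view of $W$. Let $\mu$ be the spectral law of $B$, let $\theta=\tau(\Sigma)=2/(1+\sqrt{1-4v})$, and define
$$m(\gamma,a)=v-\int f^2\,d\mu,\qquad \ell(\gamma,a)=\frac12\int\log g\,d\mu-\frac12\tau(\log\Sigma),\qquad \pi(\gamma,a)=\Big(\int\frac{d\mu}{g}\Big)^{-1}.$$

**Lemma 2.1 (Eigenvalue shrinkage).** *Let $\gamma>0$ and $a\ge0$.*

*a. The conditional expectations of $W$ and $\Sigma$, given the algebra generated by $Q$ and $N$, are $f(B)$ and $g(B)$. In particular, $m(\gamma,a)=\tau((W-f(B))^2)$.*

*b. The function $\sigma(\gamma,a)=1/m(\gamma,a)-a-1/v$ is continuous and nondecreasing in $a$. It satisfies $0<\sigma\le\gamma\theta^2$, and $\sigma=\gamma\theta^2+O(\gamma^2)$ as $\gamma\to0$, uniformly in $a$.*

The estimator uses the entrywise map to produce a view $Q$ from the data, and the eigenvalue map to produce a noisy view of the entries.

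**Algorithm 1 (AltShrink).** Start with $Q_p=0$ and $a_0=0$. For $t=0,1,2,\dots$, with $f$ and $g$ taken at $(\gamma,a_t)$:

1. Set $B_p=Q_p-X^TX/p$ and $s_t=\sigma(\gamma,a_t)$.
2. Set $R_p=f(B_p)/m(\gamma,a_t)-Q_p$ and $r^t_{ij}=\sqrt p\,(R_p)_{ij}$.
3. Let $\hat W$ have zero diagonal and off-diagonal entries $\eta_{s_t}(r^t_{ij})/\sqrt p$.
4. Output $\hat\Omega^t=I+\hat W$, the edge scores $r^t_{ij}$, and $\hat\Sigma^t=g(B_p)$ with its eigenvalues clipped to $[(1+2\sqrt v)^{-1},(1-2\sqrt v)^{-1}]$.
5. Update $Q_p\leftarrow\hat W/\operatorname{mmse}(s_t)-R_p$ and $a_{t+1}=a(s_t)$.

### 2.1 Choice of tuning parameters

The numbers $a_t$ and $s_t$ depend only on $\gamma$ and the law of $w$. The map $s\mapsto\sigma(\gamma,a(s))$ is continuous, nondecreasing and bounded. So $s_t$ increases to its smallest fixed point $s_*$, which is the smallest solution of
$$m(\gamma,a(s))=\operatorname{mmse}(s). \tag{4}$$
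We write $a_*=a(s_*)$.

## 3 Examples

The following examples specialize the results of Section 4.

### 3.1 Gaussian weights

If $w$ is Gaussian, then $a(s)=0$ and the algorithm stops changing after one iteration. Eigenvalue shrinkage is then optimal among all estimators, with error $m(\gamma,0)$.

For any other law, $\eta_s$ is nonlinear when $s>0$, so $a_*>0$. Since $m$ is strictly decreasing in $a$ (Lemma S.1), AltShrink then improves strictly on the best eigenvalue shrinkage.

### 3.2 Sparse graphs with random signs

Let $w=\pm\omega$ with probability $\varepsilon/2$ each, and $w=0$ otherwise. Suppose that $\varepsilon\le\varepsilon_0$, the constant in Theorem 4.3, or that $\varepsilon\omega^2\le0.09$. Write $\bar\Phi$ for the normal tail. At false positive rate $2\bar\Phi(c)$, the largest limiting true positive rate of any method is
$$\bar\Phi(c-\omega\sqrt{s_*})+\bar\Phi(c+\omega\sqrt{s_*}),$$
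and thresholding $|r^t_{ij}|$ attains it as $t\to\infty$.

The quantity $\gamma\theta^2$ is the limiting Fisher information for one weight when all the others are known. By Lemma 2.1, not knowing the rest of the graph costs nothing to first order in $\gamma$.

### 3.3 Minimum variance portfolio optimization

A portfolio is a vector $x$ with $\mathbf 1^Tx=1$, and its variance is $x^T\Sigma^0x$. An investor who knows $\Sigma^0$ attains variance $(1+o(1))/p$. Under the conditions of Section 4, an investor who sees only $X$ can attain $(\pi(\gamma,a_*)+o(1))/p$ and no less. The portfolio proportional to $(\hat\Sigma^t)^{-1}\mathbf 1$ reaches this value as $t\to\infty$.

## 4 Theory

We first describe what AltShrink achieves. We then show that no estimator does better, under a uniqueness condition, and finally we verify that condition.

### 4.1 Behavior of the iterates

This result needs no assumption beyond the model.

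**Lemma 4.1 (State evolution).** *Fix $t$. As $p\to\infty$, the empirical law of the pairs $(w_{ij},r^t_{ij})$ converges in probability, in quadratic Wasserstein distance, to the law of $(w,s_tw+\sqrt{s_t}z)$. Moreover, in probability,*
$$\tfrac1p\|\hat\Omega^t-\Omega^0\|_F^2\to\operatorname{mmse}(s_t),\qquad \tfrac1p\operatorname{KL}\big(N(0,\Sigma^0)\,\|\,N(0,\hat\Sigma^t)\big)\to\ell(\gamma,a_t),$$
*and $p\,x^T\Sigma^0x\to\pi(\gamma,a_t)$ for the portfolio $x$ proportional to $(\hat\Sigma^t)^{-1}\mathbf 1$.*

### 4.2 Optimality

We use the following condition on the law of $w$.

**(U)** For every $\gamma>0$ and $h\ge0$, the equation $m(\gamma,a(s)+h)=\operatorname{mmse}(s)$ has exactly one solution $s\ge0$.

The infima below range over all measurable functions of $X$, with no limit on computation.

**Theorem 4.2 (Optimality).** *Assume (U), and let $n/p\to\gamma\in(0,\infty)$.*

*a. Estimation error:*
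$$\inf_{\hat\Omega}\ \tfrac1p\,\mathbf E\|\hat\Omega-\Omega^0\|_F^2\to\operatorname{mmse}(s_*).$$

*b. Support recovery: for bounded measurable $\varphi$, put $\varphi_s(r)=\mathbf E[\varphi(w)\mid sw+\sqrt s z=r]$. Then*
$$\lim_{t\to\infty}\limsup_{p\to\infty}\ \mathbf E\Big(\mathbf E[\varphi(w_{12})\mid X]-\varphi_{s_t}(r^t_{12})\Big)^2=0 .$$
*In particular, the edge scores determine the posterior probabilities of the edges.*

*c. Downstream performance: over all predictive distributions $\hat P$ and all portfolios $x$,*
$$\inf_{\hat P}\ \tfrac1p\,\mathbf E\operatorname{KL}\big(N(0,\Sigma^0)\,\|\,\hat P\big)\to\ell(\gamma,a_*),\qquad \inf_x\ p\,\mathbf E\,x^T\Sigma^0x\to\pi(\gamma,a_*).$$

*d. Mutual information:*
$$\frac{I(\Omega^0;X)}{p^2}\to\min_{s\ge0}\Big\{\int_0^\gamma\ell(\gamma',a(s))\,d\gamma'+\frac12I_w(s)+\frac14\log\big(1-s\operatorname{mmse}(s)\big)\Big\}.$$

By Lemma 4.1, AltShrink attains the limits in parts a and c as $t\to\infty$. The lower bounds apply to the graphical lasso, CONCORD and PseudoNet under any data-driven tuning.

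### 4.3 Uniqueness

**Theorem 4.3 (Uniqueness).** *There is an absolute constant $\varepsilon_0>0$ such that (U), and hence every conclusion of Theorem 4.2, holds in each of the following cases.*

*a. Sparse graphs: $\Pr(w\ne0)\le\varepsilon_0$.*

*b. Well-conditioned matrices: $v\le0.09$, that is, the limiting condition number is at most 4.*

*c. Log-concave weights: $w$ has a log-concave density.*

Cases a and c allow every $v<1/4$. Cases a and b allow every shape of weight distribution permitted in Section 2, including discrete ones.

## 5 Discussion

For random graphs with $n$ proportional to $p$, the best possible estimation error, edge detection and downstream performance are all determined by one number, $s_*$. An efficient estimator attains them by treating eigenvalue shrinkage and entrywise shrinkage as two sources of information about the same matrix.

The results have limits. The data are Gaussian, and the weights are independent and symmetric, with a law known to the estimator. Optimality is therefore on average over the graph. We have not made $\varepsilon_0$ explicit. We have also not proved (U) for laws outside the three cases of Theorem 4.3, although we know of no law for which it fails. For such laws, Lemma 4.1 and the two-sided bound (S.9) still hold.

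---

# Supplement

For matrices, $\tau$ denotes $p^{-1}\operatorname{Tr}$. For both matrices and limiting elements, $\|A\|_2^2=\tau(A^TA)$.

## S.1 Proof of Lemma 2.1

Let $\mathbb E$ be the conditional expectation onto the algebra generated by $Q$ and $N$. The proof of part a is unchanged if $Q$ and $N$ are each a sum of pieces of the same form, built from free noises, and we condition on all the pieces. We use this extension in Lemma S.1.

*Part a.* Consider a finite model in which $W$ and $F$ are independent GOE matrices with off-diagonal variances $v/p$ and $1/p$, and $N=X^TX/p$. On the set $\|W\|_{\rm op}<\sqrt v+1/2$, the gradient in $W$ of the joint log density of $(W,Q,X)$ is
$$-\tfrac p2\big(bW-\tfrac np\Sigma-B\big).$$
Integrate by parts in $W$, using a Lipschitz cutoff that is supported on this set and equals one outside an event of exponentially small probability. We test against $P$ and $(x-W)^{-1}P$, where $P$ is a polynomial in $Q,N$ and $x<-1$. An orthonormal basis $(E_k)$ of the symmetric matrices satisfies
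$$\textstyle\sum_k\operatorname{Tr}(E_kAE_kA')=\frac12\big(\operatorname{Tr}A\operatorname{Tr}A'+\operatorname{Tr}A^TA'\big).$$
Letting $p\to\infty$ and writing $\Xi=bW-\gamma\Sigma-B$, we obtain
$$\tau(\Xi P)=0,\qquad \tau\big(\Xi(x-W)^{-1}P\big)=\tau\big((x-W)^{-1}\big)\,\tau\big((x-W)^{-1}P\big). \tag{S.1}$$

Put $x=-1-y$ with $y>0$. Then $\tau((x-W)^{-1})=-G(y)$, and
$$W(x-W)^{-1}=x(x-W)^{-1}-1,\qquad \Sigma(x-W)^{-1}=-\big(\Sigma+(x-W)^{-1}\big)/y .$$
Let $\lambda(y)$ be the left side of (2). The second identity in (S.1) becomes
$$y\,\big(\lambda(y)-B\big)\,\mathbb E\,(x-W)^{-1}=by-\gamma\,\mathbb E\Sigma .$$

Cover the spectrum of $B$ by disjoint intervals of length $\delta$, with spectral projections $\Pi_k$, and choose $y_k$ with $\lambda(y_k)$ in the $k$th interval. Multiplying on the left by $\Pi_k$ gives
$$\|\Pi_k(by_k-\gamma\mathbb E\Sigma)\|_2\le C\delta\|\Pi_k\|_2 .$$
Summing the squares and letting $\delta\to0$ gives $\mathbb E\Sigma=by(B)/\gamma=g(B)$. The first identity in (S.1) then gives $\mathbb EW=(B+\gamma g(B))/b=f(B)$.

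*Part b.* Write $D\varphi=(\varphi(\lambda)-\varphi(\lambda'))/(\lambda-\lambda')$, with the derivative on the diagonal. Let $\mathbf E_\mu$ average over independent $\lambda,\lambda'$ of law $\mu$, and let primes denote evaluation at $\lambda'$. From (2),
$$Df=\frac1b-\frac1{b+K},\qquad K=\frac{\gamma}{yy'}+\tau\big((y+1+W)^{-1}(y'+1+W)^{-1}\big). \tag{S.2}$$
In particular, $f$ and $g$ are Lipschitz. They are also analytic in $\lambda$ and in the parameters.

For a continuous kernel $\Lambda(\lambda,\lambda')$, let $Z\mapsto\Lambda\#Z$ be the bounded operator on $L^2(\tau)$ that extends $(\varphi\otimes\chi)\#Z=\varphi(B)Z\chi(B)$. We claim that, for $a>0$ and $(H,\psi)$ equal to $(W,f)$ or $(\Sigma,g)$,
$$\tau\big((W-f(B))\ \Lambda\#(H-\psi(B))\big)=\mathbf E_\mu[\Lambda\,D\psi]. \tag{S.3}$$

It suffices to treat $Z=\varphi(B)(H-\psi(B))\chi(B)$ with polynomials $\varphi,\chi$. Apply the free Stein identity $\tau(FZ)=(\tau\otimes\tau)(\partial_FZ)$. The terms in which the derivative falls on $\varphi$ or $\chi$ vanish, because $\mathbb E(H-\psi(B))=0$. Thus
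$$\tau(FZ)=-\sqrt a\ \mathbf E_\mu[(\varphi\otimes\chi)D\psi].$$
On the other hand, $\sqrt aF=(Q-af(B))-a(W-f(B))$, and the first bracket is orthogonal to $Z$. This proves (S.3).

Taking $\Lambda=1$, and using continuity at $a=0$, we get
$$m=\mathbf E_\mu Df=\mathbf E_\mu\frac1{b+b^2/K}. \tag{S.4}$$
The law $\mu$ is weakly continuous in $(\gamma,a)$ with locally bounded support, so $m$, $\ell$ and $\pi$ are continuous. By (S.2),
$$0<b^2/K\le\gamma gg',\qquad b^2/K=\gamma gg'+O(\gamma^2).$$
Also $\mathbf E_\mu gg'=\theta^2$. The bounds on $\sigma=1/m-b$ follow from (S.4) and Jensen's inequality. Monotonicity follows from the next lemma, which gives
$$\partial_a\sigma=\operatorname{Var}_\mu(Df)/m^2\ge0. \qquad\square \tag{S.5}$$

**Lemma S.1.** *Let $\Theta=\mathbf E_\mu[(Dg)^2/(gg')]$. Then $\partial_am=-\mathbf E_\mu(Df)^2$ and $\partial_a\ell=-\Theta/4$. Also $0\le\ell\le C/(1+a)$ uniformly in $\gamma$, and*
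$$\int_0^\gamma\ell(\gamma',a)\,d\gamma'\le\frac14\int_a^\infty\Big(\frac1{a'+1/v}-m(\gamma,a')\Big)da'. \tag{S.6}$$

*Proof.* If $U$ is centered and free from $Z_1,Z_2$, then $\tau(UZ_1UZ_2)=\tau(U^2)\tau(Z_1)\tau(Z_2)$. We use this identity repeatedly.

Add a view $\delta W+\sqrt\delta F'$, with $F'$ a new free semicircular. This raises $a$ by $\delta$. By the Cauchy integral formula, the two conditional expectations change by
$$\Delta_f=\sqrt\delta\,Df\#F'+O(\delta),\qquad \Delta_g=\sqrt\delta\,Dg\#F'+O(\delta)$$
in operator norm. Both changes are orthogonal to the old algebra. Hence $m$ falls by $\|\Delta_f\|_2^2=\delta\,\mathbf E_\mu(Df)^2+o(\delta)$. Likewise $\tau(\log g(B))$ changes by
$$-\tfrac12\tau\big(g(B)^{-1}\Delta_g\,g(B)^{-1}\Delta_g\big)+o(\delta)=-\tfrac12\delta\Theta+o(\delta).$$
These right derivatives are continuous, which proves the two formulas.

A second-order expansion gives $0\le\ell\le C\|\Sigma-g(B)\|_2^2$. The right side is bounded. It is also $O(1/a)$, because $\Sigma$ is a Lipschitz function of $W$ and $\|W-Q/a\|_2^2=1/a$.

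Next let $a>0$, and add samples $N'=\Sigma^{1/2}T'\Sigma^{1/2}$, with $T'$ a new free Poisson element of rate $\delta$. Put $\Lambda=Dg/(gg')$ and $Z=\Lambda\#(N'-\delta g(B))$. Since $T'$ has mean and variance $\delta$, freeness and (S.3) give
$$\tau\big((W-f(B))Z\big)=\delta\Theta,\qquad \|Z\|_2^2=\delta\,\mathbf E_\mu[\Lambda^2gg']+O(\delta^2)=\delta\Theta+O(\delta^2).$$
The estimator $f(B)+Z$ therefore shows that
$$m(\gamma+\delta,a)\le m(\gamma,a)-\delta\Theta+O(\delta^2).$$
Since $m\le1/b$, this gives $1/b-m(\gamma,a)\ge\int_0^\gamma\Theta\,d\gamma'$. Integrating over $a$ and using $\ell=\frac14\int_a^\infty\Theta\,da'$ gives (S.6). $\square$

## S.2 Proof of Lemma 4.1

We build one limiting space that describes both the entries and the spectra of the iterates.

### S.2.1 Shapes

Let $\xi^c_{ij}=\xi^c_{ji}$, for $i<j$ and colors $c\in\{1,2,3\}$, be independent standard Gaussians. A *network* is a multigraph with colored edges and two ordered roots, built from single edges by series composition $\alpha\cdot\beta$ and parallel composition $\alpha\|\beta$. We use three standard facts, each immediate by induction.

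- Every vertex lies on a simple path between the roots.
- A network is exactly one of the following: an edge; a *series* network, which is uniquely a series composition of at least two non-series networks; or a *parallel* network, which is a parallel composition of at least two non-parallel networks, unique up to order.
- Only in a series network can an inner vertex separate the roots. In a series network the inner vertices induce a connected graph, and no edge joins the roots.

A *shape* is a network whose inner vertices have even degree. It is *odd* if its roots have odd degree. Series compositions and series factors of odd shapes are odd. Let $|\alpha|$ be the number of inner vertices, and let $\alpha^T$ be $\alpha$ with its roots exchanged. Let $\langle\alpha,\beta\rangle$ be the number of isomorphisms from $\alpha$ to $\beta$, acting on vertices and edges and preserving roots and colors.

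For $i\ne j$, define
$$Z_\alpha(i,j)=p^{-|\alpha|/2}\sum_\phi\ :\!\prod_{e\in\alpha}\xi^{c(e)}_{\phi(e)}\!:$$
The sum is over injective labelings of the vertices that send the roots to $(i,j)$, and the colons denote the Wick product (Janson, 1997). Let $M_\alpha$ have off-diagonal entries $Z_\alpha(i,j)/\sqrt p$ and zero diagonal. For empty compositions, put $Z_\emptyset=1$ and $M_\emptyset=I$.

**Lemma S.2.**

*a. If $\alpha,\beta_1,\dots,\beta_k$ are non-parallel and $\beta=\beta_1\|\cdots\|\beta_k$, then at each pair $(i,j)$,*
$$Z_\alpha Z_\beta=Z_{\alpha\|\beta}+\sum_l\langle\alpha,\beta_l\rangle Z_{\beta\setminus\beta_l}+O_{L^2}(p^{-1/2}).$$

*b. If $\alpha,\beta_1,\dots,\beta_k$ are non-series and $\beta=\beta_1\cdots\beta_k$, then*
$$M_\alpha M_\beta=M_{\alpha\cdot\beta}+\langle\alpha^T,\beta_1\rangle M_{\beta_2\cdots\beta_k}+E,\qquad \mathbf E\|E\|_2^2=O(1/p).$$

*c. For every $k$, $\mathbf E\,\tau((M_\alpha M_\alpha^T)^k)=O(1)$.*

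*Proof.* Expand a product of two shapes in two stages. First choose which vertices are *matched*, meaning that they receive a common label. Then, by the product formula for Wick products, choose which coinciding edges are paired and deleted. Wick monomials on different edge multisets are orthogonal. So a summed vertex contributes $O(p)$ to the $L^2$ norm if the deletions isolate it, and $O(p^{1/2})$ otherwise. Unmatched inner vertices are never isolated, and every neighbor of an isolated vertex belongs to both shapes.

*Part a.* A term with $d$ matched inner vertices that are not isolated has norm $O(p^{-d/2})$. If $d=0$, the matched vertices form a union of inner components in both shapes. So either nothing is deleted, or all of $\alpha$ is deleted along an isomorphism with some $\beta_l$.

*Part b.* For $i\ne j$, consider $p^{-1/2}\sum_xZ_\alpha(i,x)Z_\beta(x,j)$. Here $i$ may be matched with an inner vertex of $\beta$, and $j$ with an inner vertex of $\alpha$. We do not count $x$ as matched. Call a matched vertex *costly* if it is $i$, is $j$, or is not isolated. A term with $d$ costly vertices has norm $O(p^{(1-d)/2})$ if $x$ is isolated, and $O(p^{-d/2})$ otherwise.

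The term with no matching is $Z_{\alpha\cdot\beta}$. If some vertex is matched, follow a path in $\alpha$ from it to $i$ that avoids $x$. This path must meet a costly vertex. So the only other terms that survive have $x$ isolated and exactly one costly vertex $u$.

In such a term, every path in $\alpha$ from $x$ to $i$ passes through $u$. Since $\alpha$ is non-series, $u=i$, and all of $\alpha$ is deleted. In $\beta$, the vertex $u$ is inner and separates $x$ from $j$, and the part of $\beta$ between $x$ and $u$ is isomorphic to $\alpha^T$. This part is non-series, so it is $\beta_1$. This gives the stated term when $k\ge2$.

A diagonal entry is $p^{-1}\sum_xZ_\alpha(i,x)Z_\beta(x,i)$. A term is $O(p^{-1/2})$ unless $x$ and all matched inner vertices are isolated. That forces an isomorphism of $\alpha^T$ with $\beta$, which gives the stated term when $k=1$.

*Part c.* This is the usual trace bound for graph matrices. The trace is a sum over labelings of $2k$ copies of $\alpha$, arranged cyclically, with the factor $p^{-k(|\alpha|+1)}$. A labeling contributes only if every edge is paired with an edge of another copy. So every label appears in at least two copies.

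In each of the $2k-2$ middle copies, one root appears in an earlier copy and the other in a later copy. Each edge on a path between them is paired with an earlier or a later copy. Hence some vertex on this path appears both earlier and later. If there are $L$ distinct labels, then $2k(|\alpha|+2)\ge2L+2k-2$. Thus $L\le k(|\alpha|+1)+1$, as required. $\square$

### S.2.2 The limiting space

Let $\mathcal H$ be the Hilbert space spanned by the odd shapes, with inner product $\langle\cdot,\cdot\rangle$, together with an orthogonal unit vector $1$. A finite combination $x$ defines a matrix $x_p$ through $1\mapsto I$ and $\alpha\mapsto M_\alpha$. Write $A_p\rightsquigarrow x$ if, for each $\epsilon>0$, there is a finite combination $x'$ such that $\|x-x'\|<\epsilon$, and $\|A_p-x'_p\|_2<\epsilon$ with probability tending to one. The space $\mathcal H$ has two descriptions.

*Entries.* Part a of Lemma S.2 is the recursion for Wick products of Gaussians. Its error stays negligible under further multiplication, by hypercontractivity. For nonempty $\beta$, the average of $Z_\beta(i,j)$ over all pairs tends to zero in $L^2$. So the empirical moments of the entries of non-parallel shapes converge in probability to those of centered Gaussians with covariance $\langle\cdot,\cdot\rangle$. Parallel shapes become their Wick products.

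Thus $\mathcal H\ominus1$ is the space of square integrable functions of these Gaussians that change sign when all the odd Gaussians do. If matrices converge under $\rightsquigarrow$ to elements of $\mathcal H\ominus1$, then the joint empirical law of their rescaled entries converges in quadratic Wasserstein distance.

Moreover, $\rightsquigarrow$ commutes with applying an odd Lipschitz function to the rescaled off-diagonal entries. For a finite combination, this follows by approximating the result in Gaussian $L^2$ by a polynomial in finitely many non-parallel shapes. The Lipschitz bound extends it to all limits. By uniform integrability, it also holds for odd continuous functions of linear growth.

*Spectra.* Series composition identifies $\mathcal H$ with the full Fock space over the span of the odd non-series shapes. Part b of Lemma S.2 says that left multiplication by $M_\alpha$ acts as creation of $\alpha$ plus annihilation of $\alpha^T$. By part c and Hölder's inequality, the errors stay negligible in every polynomial.

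So $\mathcal H$ is the $L^2$ space of the tracial von Neumann algebra generated by these operators. By the Fock space construction, orthogonal symmetric vectors in the span of the odd non-series shapes are free semicircular elements (Mingo and Speicher, 2017). Two rules follow.

1. If $A_p\rightsquigarrow x$ is symmetric and $\varphi$ is Lipschitz, then $\varphi(A_p)\rightsquigarrow\varphi(x)$. For finite combinations, this follows from convergence of moments and polynomial approximation. It extends to all limits because $\|\varphi(A)-\varphi(A')\|_2\le\operatorname{Lip}(\varphi)\|A-A'\|_2$.
2. If $A_p\rightsquigarrow x$, $A'_p\rightsquigarrow y$, and $\|A_p\|_{\rm op}\le C$ with probability tending to one, then $A_pA'_p\rightsquigarrow xy$. To see this, first replace $y$ by a finite combination $y'$. Write $y'_p$ as a matrix of operator norm at most $\|y'\|_{\rm op}+1$ plus a remainder whose moments all vanish in the limit. Then approximate $x$ by a finite combination.

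Let $e_c$ be the single edge of color $c$. Write $w_{ij}=\psi(\xi^1_{ij})$ with $\psi$ odd. Then $W_p\rightsquigarrow W:=\psi(e_1)$. The Hermite expansion of $\psi$ involves only $e_1$ and multiple edges, so $W$ is semicircular with variance $v$.

Write $X^TX/p=(\Sigma^0)^{1/2}T_p(\Sigma^0)^{1/2}$, where $T_p$ is an independent Wishart matrix. Since $T_p$ is rotation invariant, we may give it the eigenvectors of a GOE matrix with off-diagonal entries $\xi^2_{ij}/\sqrt p$, with the eigenvalues in the same order. Then $T_p\rightsquigarrow T:=\chi(e_2)$, where $\chi$ is the monotone map from the semicircle law to the free Poisson law. If $\chi$ has a jump, we approximate it in $L^2$ by Lipschitz functions. By the two rules, $X^TX/p\rightsquigarrow N$.

Finally, decompose
$$\mathcal H=\mathbf R1\oplus\mathbf RW\oplus\mathcal G\oplus\mathcal F .$$
Here $\mathcal G$ is spanned by $e_2$, $e_3$ and the odd series shapes. The space $\mathcal F$ is the orthogonal complement of $W$ in the span of $e_1$ and the odd parallel shapes. The two descriptions give the following facts.

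**(G)** A symmetric unit vector $z\in\mathcal G$ is a standard Gaussian independent of $e_1$. The $\mathcal G$-component of an odd entrywise function of $(e_1,z)$ is a multiple of $z$, because Wick products of order at least two are parallel.

**(F)** A symmetric unit vector $F\in\mathcal F$ is a standard semicircular element free from $W,e_2,e_3$. The $\mathcal F$-component of any element of the algebra generated by these four is a multiple of $F$, because tensors of order at least two are series.

### S.2.3 The induction

We prove a more general statement, needed in Section S.3. Suppose that we also observe $Y_h=\sqrt h\,W_p+M_{e_3}$, where $h\ge0$. Modify Algorithm 1 by adding $\sqrt h\,Y_h$ to $B_p$, taking $f,g,m$ at $(\gamma,a_t+h)$, and setting $s_t=\sigma(\gamma,a_t+h)+h$. We claim that
$$Q_p\rightsquigarrow a_tW+\sqrt{a_t}\,F_t,\qquad R_p\rightsquigarrow s_tW+\sqrt{s_t}\,z_t, \tag{S.7}$$
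for symmetric unit vectors $F_t\in\mathcal F$ and $z_t\in\mathcal G$. The first relation holds at $t=0$.

Assume the first relation, and drop the index $t$. By (F), the limit of $B_p$ is the element $B$ of Section 2 with parameter $a+h$. Lemma 2.1, the free Stein identity and (S.4) give
$$\tau(f(B))=0,\quad \tau(f(B)W)=\tau(f(B)^2)=v-m,\quad \tau(f(B)F)=\sqrt a\,m,\quad \tau(f(B)e_3)=\sqrt h\,m .$$
So $R=f(B)/m-Q$ is orthogonal to $1$ and to $F$, and by (F) it is orthogonal to all of $\mathcal F$. Using $s=1/m-a-1/v$, we find
$$\tau(RW)=sv,\qquad \tau(R^2)=s^2v+s,\qquad \tau(Re_3)=\sqrt h . \tag{S.8}$$
This proves the second relation.

The function $\eta_s$ is odd and continuous, and it has linear growth. Indeed, if $\rho$ is the density of $\sqrt s\,w+z$, then $\mathbf E[e^{z^2/2}\mid r]=1/(\sqrt{2\pi}\rho(r/\sqrt s))$. Jensen's inequality then gives $\mathbf E[z^2\mid r]\le C(1+r^2)$.

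So the next $Q_p$ converges to $Q=\eta_s(R)/\operatorname{mmse}(s)-R$, with $\eta_s$ applied entrywise. Gaussian integration by parts gives $\mathbf E[\eta_s(r)z]=\sqrt s\operatorname{mmse}(s)$. By (G), $Q$ is therefore orthogonal to $\mathcal G$. The computation leading to (S.8) now gives $\tau(QW)=a(s)v$ and $\tau(Q^2)=a(s)^2v+a(s)$. This is the first relation at $t+1$.

The statements about the entries and the Frobenius error follow from (S.7). Clipping does not change the limit $g(B)=\mathbb E\Sigma$, and $\tau(\Sigma g(B)^{-1})=1$. So the normalized Kullback–Leibler divergence tends to $\ell(\gamma,a_t+h)$.

The model and the algorithm are equivariant under sign changes of the variables. For an equivariant matrix $A$ of bounded operator norm, $\mathbf 1^TA\mathbf 1$ is thus distributed as a quadratic form in independent signs, and $\mathbf 1^TA\mathbf 1/p-\tau(A)\to0$ in probability. So $p$ times the portfolio variance tends to
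$$\frac{\tau\big(g(B)^{-1}\Sigma g(B)^{-1}\big)}{\tau\big(g(B)^{-1}\big)^2}=\pi(\gamma,a_t+h).\qquad\square$$

## S.3 Proof of Theorem 4.2

The estimation error of the algorithm bounds the mutual information from below, and its prediction loss bounds the mutual information from above. We show that these two bounds coincide, which forces the algorithm to be optimal.

Let $s_*(\gamma,h)$ be the smallest fixed point of
$$\Psi(s)=\sigma(\gamma,a(s)+h)+h ,$$
and put $a_*=a(s_*)$ and $m_*=\operatorname{mmse}(s_*)$. The difference $\Psi(s)-s$ has the sign of $\operatorname{mmse}(s)-m(\gamma,a(s)+h)$. So the fixed points are the solutions in (U).

*Step 1: two bounds.* Define
$$D_p(h)=\mathbf E\operatorname{Var}(w_{12}\mid X,Y_h),\qquad J_p(h)=p^{-2}I(W_p;X\mid Y_h),$$
$$j_p(k,h)=p^{-1}I(W_p;X_{k+1,\cdot}\mid X_{1\cdot},\dots,X_{k\cdot},Y_h).$$
The quantity $p\,j_p(k,h)$ is the smallest expected Kullback–Leibler loss in predicting the next row. The sequence $j_p(k,h)$ is uniformly bounded and nonincreasing in $k$.

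By Section S.2.3, letting $t\to\infty$,
$$\limsup_p D_p(h)\le m_*(\gamma,h),\qquad \limsup_p j_p(\lfloor\gamma p\rfloor,h)\le\ell(\gamma,a_*+h).$$
To pass from convergence in probability to expectations, we project $\hat W$ onto the ball $\|\cdot\|_2\le1$. This changes it with vanishing probability and makes its error uniformly integrable. The prediction loss is already bounded.

The identity of Guo et al. (2005), applied with and without conditioning on $X$, gives
$$J_p(h)-J_p(H)=\frac{p-1}{4p}\int_h^H\big(\operatorname{mmse}(h')-D_p(h')\big)dh'.$$
The chain rule gives $J_p(h)=p^{-1}\sum_{k<n}j_p(k,h)$. Since $J_p(H)\ge0$, Fatou's lemma yields
$$\frac14\int_h^\infty\big(\operatorname{mmse}(h')-m_*(\gamma,h')\big)dh'\ \le\ \liminf J_p(h)\ \le\ \limsup J_p(h)\ \le\ \int_0^\gamma\ell\big(\gamma',a_*(\gamma',h)+h\big)d\gamma'. \tag{S.9}$$
This step does not use (U).

*Step 2: an identity.* Apply (S.9) to Gaussian weights of variance $v$, for which $a_*=0$ and $m_*=m(\gamma,h)$. The result is the reverse of (S.6). So (S.6) is an equality, and it involves the weights only through $v$.

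Consequently the function
$$\mathcal I(\gamma,a)=\frac14\log(1+va)+\int_0^\gamma\ell(\gamma',a)\,d\gamma'$$
satisfies $\partial_\gamma\mathcal I=\ell$ and $\partial_a\mathcal I=m/4$.

*Step 3: the bounds coincide.* Return to general weights, and define
$$\Phi(\gamma,h;s)=\mathcal I(\gamma,a(s)+h)+\frac12I_w(s)-\frac14\log\big(1+v(a(s)+s)\big).$$
By (1) and Step 2,
$$\partial_s\Phi=\frac{a'(s)}4\big(m(\gamma,a(s)+h)-\operatorname{mmse}(s)\big).$$
The map $\Psi$ is positive and bounded. Under (U), it follows that $\Psi(s)>s$ below $s_*$ and $\Psi(s)<s$ above $s_*$. So $s_*$ minimizes $\Phi$. By uniqueness and compactness, $s_*$ is also continuous in $(\gamma,h)$.

The envelope theorem now shows that $\Phi_*=\min_s\Phi$ satisfies
$$\partial_\gamma\Phi_*=\ell(\gamma,a_*+h),\qquad \partial_h\Phi_*=m_*/4 .$$
At $\gamma=0$ we have $\partial_a\mathcal I=1/(4b)$, so the minimizer is $s=h$ and $\Phi_*(0,h)=I_w(h)/2$.

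At $h=0$, the right side of (S.9) is therefore $\Phi_*(\gamma,0)$. The left side, truncated at $H$, is
$$\Phi_*(\gamma,0)-\big(\Phi_*(\gamma,H)-\Phi_*(0,H)\big)=\Phi_*(\gamma,0)-\int_0^\gamma\ell(\gamma',a_*+H)\,d\gamma'.$$
By Lemma S.1, the last integral tends to zero as $H\to\infty$. So $J_p(0)\to\Phi_*(\gamma,0)$. Substituting (1) gives part d.

Since the lower bound in (S.9) is attained, $\int_0^H(m_*-D_p)\,dh\to0$ for every $H$. The function $D_p$ is nonincreasing and $m_*$ is continuous. Averaging over $[h,h+\delta]$ and letting $\delta\to0$ gives
$$D_p(h)\to m_*(\gamma,h)\qquad\text{for every }h\ge0. \tag{S.10}$$
The case $h=0$ is part a.

*Step 4: part c.* The sums $p^{-1}\sum_{k<\gamma p}j_p(k,0)$ have nonincreasing terms, and they converge to the differentiable function $\Phi_*(\gamma,0)$. Hence $j_p(n,0)\to\ell(\gamma,a_*)$, which is the first claim.

Let $\bar\Sigma=\mathbf E[\Sigma^0\mid X]$. The expected prediction loss of $N(0,\hat\Sigma^t)$ exceeds that of $N(0,\bar\Sigma)$ by exactly $\mathbf E\operatorname{KL}(N(0,\bar\Sigma)\|N(0,\hat\Sigma^t))$. The former is asymptotically optimal, and all the spectra lie in a fixed compact subset of $(0,\infty)$. So $\mathbf E\|\bar\Sigma-\hat\Sigma^t\|_2^2\to0$ as $p\to\infty$ and then $t\to\infty$.

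The smallest conditional expected portfolio variance is $1/(\mathbf 1^T\bar\Sigma^{-1}\mathbf 1)$. By sign equivariance, $\mathbf 1^T\bar\Sigma^{-1}\mathbf 1/p-\tau(\bar\Sigma^{-1})\to0$ in probability. This gives the second claim.

*Step 5: part b.* We first identify the whole posterior of $w_{12}$ when $h>0$. Fix such an $h$, let $t=t(p)\to\infty$ slowly, and write $s=s_*(\gamma,h)$. Put $r=r^t_{12}$ and
$$u=\sqrt{hp}\,(Y_h)_{12}=hw_{12}+\sqrt h\,\xi^3_{12}.$$
Let $\nu$ be the law of $w_{12}$ given $X$ and all the other entries of $Y_h$. The full posterior is proportional to $e^{ux-hx^2/2}\nu(dx)$; call its mean $k_\nu(u)$. By (S.10), the algorithm's estimate is close in mean square to the posterior mean. By exchangeability of the pairs,
$$k_\nu(u)-\eta_s(r)\to0\quad\text{in probability.} \tag{S.11}$$

By (S.7) and (S.8), $R$ equals $sW+\sqrt h\,e_3$ plus a combination of $e_2$ and series shapes. The $(1,2)$ entries of these last shapes do not involve $\xi^3_{12}$. So $r-u=\zeta+o_P(1)$, where $\zeta$ does not depend on $\xi^3_{12}$. Since $r$ and $u$ are tight, so is $\zeta$.

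The random measure $\nu$ is tight as well, because its mean is the law of $w$. Take a subsequential limit in law of $(w_{12},\nu,\zeta,u)$. The map $(\nu,u)\mapsto k_\nu(u)$ is continuous, so (S.11) gives $k_\nu(u)=\eta_s(\zeta+u)$ in the limit. Given $(w_{12},\nu,\zeta)$, the variable $u$ is Gaussian. Hence this equality holds for every real $u$.

Both sides are logarithmic derivatives of Laplace transforms. So $e^{-hx^2/2}\nu(dx)$ is proportional to the law of $w$ tilted by $e^{\zeta x-sx^2/2}$. The limiting posterior of $w_{12}$ is therefore the posterior in the scalar model given $r=\zeta+u$. For bounded continuous $\varphi$, it follows that
$$\mathbf E\operatorname{Var}\big(\varphi(w_{12})\mid X,Y_h\big)\to\mathbf E\big(\varphi(w)-\varphi_s(sw+\sqrt sz)\big)^2 .$$
Approximation in $L^2$ of the law of $w$ extends this to bounded measurable $\varphi$.

Discarding $Y_h$ can only increase the left side. As $h\to0$, the right side tends to its value at $s_*(\gamma,0)$. By Lemma 4.1, the estimator $\varphi_{s_t}(r^t_{12})$, computed from $X$ alone, attains that value as $t\to\infty$. Its mean square distance from the posterior mean must therefore vanish. $\square$

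## S.4 Proof of Theorem 4.3

The map $\Psi$ is positive and bounded, so it has a fixed point. It suffices to show that $\Psi'<1$ at every fixed point.

*The slope.* Let $s$ be a fixed point, and take all spectral quantities at $(\gamma,a(s)+h)$. On the entry side, put
$$V=s\operatorname{Var}(w\mid r)=\operatorname{Var}(z\mid r),\qquad u=\mathbf EV=s\operatorname{mmse}(s)\in(0,1).$$
Then $a'(s)=\operatorname{Var}(V)/u^2$.

On the spectral side, put $q=b/(b+K)\in(0,1)$ and $\bar q=\mathbf E_\mu q$. By (S.2) and (S.4), $Df=(1-q)/b$ and $bm=1-\bar q$. At a fixed point, $\bar q=(s-h)m\le u$. By (S.5),
$$\Psi'(s)=\frac{\operatorname{Var}(V)}{u^2}\cdot\frac{\operatorname{Var}_\mu(q)}{(1-\bar q)^2}. \tag{S.12}$$

*Case c.* The posterior of $w$ given $r$ is $s$-strongly log-concave, so $V\le1$ by the Brascamp–Lieb inequality. Hence $\operatorname{Var}(V)\le u(1-u)$. Also $\operatorname{Var}_\mu(q)<\bar q(1-\bar q)$. Since $\bar q\le u$, (S.12) is less than one.

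*A moment comparison.* The other two cases use the odds $\omega=q/(1-q)=b/K$. For a positive random variable $U$, write $c_k(U)=\mathbf EU^k/(\mathbf EU)^k$.

Suppose that $\varphi>0$ is nondecreasing and $\varphi(x)/x$ is nonincreasing. The functions $\varphi(x)/\mathbf E\varphi(U)$ and $x/\mathbf EU$ are nondecreasing, have equal means, and cross once. So the first is smaller in the convex order, and $c_k(\varphi(U))\le c_k(U)$ for $k\ge1$ and for $k=-1$.

By (S.2), $K$ decreases in $y$ and $yK$ increases in $y$. Since $g$ is proportional to $y$, the odds $\omega$ are a function of the above type in each of $g$ and $g'$. Averaging over one argument preserves this property in the other. Similarly, $1/\omega$ is such a function of $1/g$ and of $1/g'$. Applying the comparison twice gives
$$c_k(\omega)\le c_k(g)^2,\qquad c_k(1/\omega)\le c_k(1/g)^2. \tag{S.13}$$
Since $g(B)=\mathbb E\Sigma$, Jensen's inequality gives $c_k(g)\le\tau(\Sigma^k)/\theta^k$. In particular, $c_{-1}(g)\le\theta$.

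Put $\rho=\omega(1-\bar q)/\bar q$. The variable $q$ is concave in $\omega$, and $1-q$ is concave in $1/\omega$. So $\mathbf E_\mu\rho\ge1$ and $\mathbf E_\mu\rho^{-1}\ge1$. The product of these two means is $c_{-1}(\omega)\le\theta^2$. Thus
$$1\le\mathbf E_\mu\rho\le\theta^2,\qquad 1\le\mathbf E_\mu\rho^{-1}\le\theta^2. \tag{S.14}$$

*Case a.* We have $1\le\theta\le2$. The moment $\tau(\Sigma^{5/4})$ is bounded uniformly over $v<1/4$, because the semicircle density vanishes like a square root at its edge. For $u\le1/2$, (S.13) and (S.14) give
$$\operatorname{Var}_\mu(q)\le\mathbf E_\mu\omega^{5/4}\le C(\mathbf E_\mu\omega)^{5/4}\le C'u^{5/4}.$$
Since $V\le\mathbf E[z^2\mid r]$, Hölder's inequality gives
$$\mathbf EV^2\le u^{7/8}(\mathbf Ez^{18})^{1/8}.$$
So $\Psi'(s)\le C''u^{1/8}$, with $C''$ absolute.

It remains to make $u$ small. Let $\varepsilon=\Pr(w\ne0)$. Soft thresholding $r/\sqrt s$ at level $c$ estimates $\sqrt s\,w$, and its risk shows that, for every $s$,
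$$u\le\varepsilon(1+c^2)+2\,\mathbf E(z-c)_+^2 .$$
With $c=\sqrt{2\log(1/\varepsilon)}$, the right side tends to zero with $\varepsilon$. This proves case a.

*Case b.* We show that $\operatorname{Var}(V)\le2$ and that $\operatorname{Var}_\mu(q)\le0.46\,\bar q^2(1-\bar q)^2$. Since $\bar q\le u$, (S.12) is then at most $0.92$.

Let $\psi$ be the logarithmic derivative of the density of $\sqrt s\,w+z$, evaluated at that variable. Then $V=1+\psi'$ and $\mathbf E[z^2-1\mid r]=\psi'+\psi^2$. Integration by parts gives $\mathbf E[\psi'\psi^2]=-\mathbf E\psi^4/3$. Therefore
$$2=\operatorname{Var}(z^2)\ge\mathbf E(\psi'+\psi^2)^2=\mathbf E(\psi')^2+\tfrac13\mathbf E\psi^4\ge\operatorname{Var}(V).$$

For the second bound, $v\le0.09$ gives $\theta\le10/9$ and
$$c_2(g)\le\frac{\tau(\Sigma^2)}{\theta^2}=\frac{1+\sqrt{1-4v}}{2\sqrt{1-4v}}\le\frac98 .$$
By (2) and (3), $1+f=1/g+G(y)/b$, and both terms decrease in $y$. So $\operatorname{Var}_\mu(1/g)\le\operatorname{Var}_\mu(f)\le v$. Also $\mathbf E_\mu(1/g)\ge1/\theta$. Hence $c_2(1/g)\le1+v\theta^2\le9/8$.

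By the convexity of $x\mapsto x^{-2}$,
$$\Big(\frac{q-\bar q}{\bar q(1-\bar q)}\Big)^2=\frac{(\rho-1)^2}{(1-\bar q+\bar q\rho)^2}\le(1-\bar q)(\rho-1)^2+\bar q\,(\rho^{-1}-1)^2 .$$
By (S.13) and (S.14), each of $\mathbf E_\mu(\rho-1)^2$ and $\mathbf E_\mu(\rho^{-1}-1)^2$ is at most
$$\theta^4\Big(\big(\tfrac98\big)^2-1\Big)+(\theta^2-1)^2\le\Big(\frac{100}{81}\Big)^2\frac{17}{64}+\Big(\frac{19}{81}\Big)^2<0.46 .$$
This proves case b. $\square$
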